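# A Lee–Yang theorem for Jack polynomials, and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Jack polynomials whose consecutive parts differ by a bounded amount have no zeros when all variables lie near a given segment of the positive axis. The neighborhood does not depend on the number $n$ of variables, and the Jack parameter is arbitrary. We deduce a complete $1/n$-expansion of Jack polynomials and Bessel functions with no smallness assumption on the arguments.

## 1. Jack polynomials and Bessel functions ([M, OO])

Fix $\theta>0$, the inverse of Macdonald's parameter $\alpha$. We treat two families together, labelled by $\kappa\in\{0,1\}$:
$$
Z_n(a;x)=\frac{P_a(1+x_1,\dots,1+x_n;\theta)}{P_a(1,\dots,1;\theta)}\quad(\kappa=1),\qquad Z_n(a;x)=F(a,x;\theta)\quad(\kappa=0).
$$
Here $P_a$ is the Jack polynomial and $F$ is the Bessel function. For $\theta=\frac12,1,2$ the latter is the orthogonal, unitary or symplectic Harish-Chandra–Itzykson–Zuber integral. The binomial formula of Okounkov and Olshanski [OO, (3.2), (4.2)] reads
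$$
Z_n(a;x)=\sum_\mu\frac{P^*_\mu(a)\,Q_\mu(x)}{\prod_{(i,j)\in\mu}(n\theta+j-1-\theta(i-1))}.\tag{1.1}
$$
Here $Q_\mu$ is the dual Jack polynomial and $P^*_\mu$ is the shifted Jack polynomial, to be replaced by $P_\mu$ when $\kappa=0$.

Put $\sigma(x)=1+\kappa x$, $\varphi(x)=\int_0^x dy/\sigma(y)$ and $\Omega=\{\operatorname{Re}\sigma>0\}$. For a function $h$ write $h[x]=\sum h(x_j)$. Let $w$ have the Dirichlet distribution, with density proportional to $\prod w_j^{\theta-1}$ on the simplex $\sum w_j=1$. Define $x'_1,\dots,x'_{n-1}$ by
$$
g_w(y)=\sum_j\frac{w_j}{y-x_j}=\frac{\prod(y-x'_k)}{\prod(y-x_j)}.
$$
After this substitution (see [A]), the integral representation of [OO, section 6] and its Bessel limit become
$$
Z_n(a;x)=\mathbb E\Big[e^{a_n(\varphi[x]-\varphi[x'])}Z_{n-1}(a_1,\dots,a_{n-1};x')\Big].\tag{1.2}
$$
The $x'_k$ lie in the convex hull of the $x_j$. So (1.2) defines $Z_n$ for all real $a$ as a symmetric holomorphic function on $\Omega^n$, positive at real points. Its Taylor coefficients are polynomials in $a$, so (1.1) persists, and so do the identities
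$$
Z_n(a+c;x)=e^{c\varphi[x]}Z_n(a;x),\qquad \sum\sigma(x_j)\,\partial_jZ_n=\Big(\sum a_i\Big)Z_n.\tag{1.3}
$$

On a contour around a compact convex set containing the $x_j$, the function $|g_w|$ is bounded below. Integrating $\varphi g_w'/g_w$ shows that $\varphi[x]-\varphi[x']$ is bounded. Hence $|Z_n|\le e^{Cn^2}$ if $|a_i|\le Cn$ and the $x_j$ stay in a compact subset of $\Omega$.

Put $l_i=a_i+\kappa\theta(n-i)$. We call $a$ *$L$-regular* if
$$
0\le l_i-l_{i+1}\le L,\qquad i=1,\dots,n-1.
$$
This property passes to $(a_1,\dots,a_m)$, which will always be the index of $Z_m$. Let $Y_n$ denote the function $Z_n$ with parameter $1$ and index $a/\theta$. For distinct $l_i$ it is
$$
Y_n(x)=\mathrm{const}\cdot\det\big[e^{l_i\varphi(x_j)/\theta}\big]\Big/\prod_{i<j}(x_i-x_j).\tag{1.4}
$$

Positive constants $c,C$ may depend on $\theta$, $L$ and the domains considered, but not on $n$, $a$, $x$.

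## 2. Zeros of exponential sums

**Proposition.** *Let $\alpha_0<\dots<\alpha_m$ satisfy $\alpha_i-\alpha_{i-1}\le d$, and let $S$ be a closed horizontal strip of width less than $\pi/d$. A nonzero sum $f=\sum c_ie^{\alpha_iy}$ has at most $m$ zeros in $S$. If it has $m$, then $\operatorname{Im}f'/f\le0$ on the upper edge of $S$ and $\operatorname{Im}f'/f\ge0$ on the lower edge.*

*Proof.* We use induction on $m$, the case $m=0$ being clear. We may assume that $\alpha_m=0$ and that $\mathbb R$ lies inside $S$.

Suppose first that all $c_i\neq0$, that $f$ has at least $m$ zeros inside $S$, and that $f'$ has $m-1$ zeros in $S$. Take a slightly wider strip, of width $W$, with no zeros of $ff'$ on its edges. Let $N\ge m$ be the number of zeros of $f$ in it.

Let $\vartheta_\pm$ be continuous arguments of $z=f'/f$ on the upper and lower edges, with $\vartheta_\pm(-\infty)=\mp\pi$. Then
$$
\vartheta'_\pm=\operatorname{Im}(f''/f')-|z|\sin\vartheta_\pm .
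$$
By the induction hypothesis for $f'$, the function $\vartheta_+$ cannot cross a multiple of $\pi$ upwards, and $\vartheta_-$ cannot cross one downwards. In particular $\vartheta_+\le0\le\vartheta_-$. The argument principle gives
$$
\vartheta_-(+\infty)-\vartheta_+(+\infty)=|\alpha_{m-1}|W+2\pi(m-N).
$$
Hence $N=m$, and the left side is less than $\pi$. It follows that $-\pi<\vartheta_+\le0\le\vartheta_-<\pi$ throughout. These are the required inequalities, on every slightly wider strip.

The same applies to $f+\varepsilon$ for all small complex $\varepsilon$. If $f'$ vanished at a point $y_0$ on an edge of $S$, the inequalities just outside $S$ would force $f''(y_0)/(f(y_0)+\varepsilon)<0$ for all these $\varepsilon$. This is absurd, so the zeros of $f'$ in $S$ are interior.

Now for $b\in(\operatorname{int}S)^m$ put $b_0=y$ and
$$
D(y,b)=\det[e^{\alpha_ib_j}]_{i,j=0}^m\Big/\prod_{0\le i<j\le m}(b_i-b_j),\qquad f_b(y)=D(y,b)\prod_{j\ge1}(y-b_j).
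$$
The set of $b$ for which no coefficient of $f_b$ vanishes is connected and dense. Consider its subset where $f_b'$ has $m-1$ zeros inside $S$. This subset is open, it is closed by the previous paragraph, and it is nonempty by Rolle's theorem. So it is the whole set, and on it $D(\cdot,b)$ has no zeros in $S$.

By Hurwitz's theorem, a zero of $D$ in $(\operatorname{int}S)^{m+1}$ would remain a zero when $y$ is varied. By symmetry $D$ would then vanish identically. Thus $D$ has no zeros there. Therefore no nonzero $f$ has $m+1$ interior zeros, and one with interior zeros $b_1,\dots,b_m$ is proportional to $f_b$. The inequalities follow by continuity in $b$. Zeros on the edges are handled by widening $S$. ∎

**Corollary.** *The Schur polynomial $s_\lambda(X_1,\dots,X_n)$ does not vanish when all $X_j$ lie in an open sector with vertex $0$ and opening $\pi/(1+\max_{i<n}(\lambda_i-\lambda_{i+1}))$.*

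Let the zeros $b_j$ be real, and put $h(t)=d\coth(dt)$. Apply the minimum principle in the strip of height $\pi/2d$ above $\mathbb R$, first in the variable $y$ and then in the variable $b_j$. It gives
$$
\operatorname{Im}z(y)\le\sum_j\operatorname{Im}h(y-b_j)\quad\Big(0<\operatorname{Im}y<\frac\pi{2d}\Big),\qquad
\frac{\partial z(y)}{\partial b_j}\ge-h'(y-b_j)\quad(y\in\mathbb R).\tag{2.1}
$$
By the first inequality, $z-\sum h(y-b_j)$ is nonincreasing on $\mathbb R$. Its limits at $\pm\infty$ give
$$
\alpha_m-md\le z(y)-\sum_j h(y-b_j)\le\alpha_0+md.\tag{2.2}
$$

## 3. Symmetric holomorphic functions

Let $U$ be a bounded convex domain and $K\subset U$ a compact set. For $x,x'\in K^n$ put
$$
\operatorname{dist}(x,x')=\sup\big|h[x]-h[x']\big|,
$$
the supremum being over $h$ holomorphic near $K$ with $|h|\le1$ on $K$. Write $\|A\|_U$ for the supremum of $|A|$ on $U^n$.

**Lemma.** *Let $A$ be symmetric and holomorphic, with $\|A\|_U\le1$, and let $x\in K^n$. There is a function $p$, holomorphic near $K$ and bounded on $K$ by $C/n$, such that for all $x'\in K^n$*
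$$
\big|A(x')-A(x)-p[x']+p[x]\big|\le C\big(n^{-2}\operatorname{dist}(x,x')^2+n^{-10}\big).\tag{3.1}
$$
*In particular,*
$$
|A(x')-A(x)|\le C\big(n^{-1}\operatorname{dist}(x,x')+n^{-10}\big),\qquad|\partial_jA(x)|\le C/n.\tag{3.2}
$$

*Proof.* We may assume $n$ is large. We first show that for any positive measure $\omega$ on the closed unit disc, of mass at most $1-CD^3/n$, there are $n$ points in that disc with
$$
\frac1n\sum_jz_j^k=\int z^k\,d\omega,\qquad1\le k\le D.\tag{3.3}
$$
By Carathéodory's theorem we may take $\omega$ to have $2D+1$ atoms. Round their masses down to multiples of $1/n$. The missing power sums satisfy $|p_k|\le2D+1$. Choose an integer $M=O(D^2)$ with $\sum|p_k|/M\le\log2$. The $D$ numbers with power sums $p_k/M$ have elementary symmetric functions with $\sum_{k\ge1}|e_k|\le1$, so they lie in the disc. Add $M$ copies of them and put the remaining points at $0$. This proves (3.3).

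Map $U$ conformally onto the unit disc, so that $K\subset\{|z|\le\rho\}$, and fix $\rho<\rho_1<1$. Sweep the empirical measure of $x$ onto the circle $|z|=\rho_1$. Its density there is at least $4\varepsilon=(\rho_1-\rho)/(\rho_1+\rho)$. Consequently its moments of orders $1,\dots,D$, perturbed by any $h_k$ with $\|h\|=\sum|h_k|\rho_1^{-k}\le\varepsilon$, are the moments of a positive measure of mass $1-2\varepsilon$ on this circle.

Take $D=[n^{1/4}]$. For $d\le D$ the homogeneous component $A_d$ is a polynomial in these moments. By (3.3) it is bounded by $\rho_1^d$ on the ball $\|h\|\le\varepsilon$. So $\sum_{d\le D}A_d$ is bounded on this ball, while the remaining components contribute $O(\rho^D)$ on $K^n$.

Replacing $x$ by $x'$ corresponds to $\|h\|\le C\operatorname{dist}(x,x')/n$. The linear term in $h$ is $\sum c_kh_k$ with $|c_k|\le C\rho_1^{-k}$. Put $p=n^{-1}\sum c_kz^k$. Then (3.1) is Cauchy's estimate when $\|h\|\le\varepsilon/2$, and is trivial otherwise. For the derivative in (3.2), enlarge $K$ and move one point. ∎

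## 4. Lee–Yang theorem

Our main result is the following.

**Theorem.** *Let $\theta>0$, $L>0$, and let $I\subset\Omega$ be a compact real interval. There is a complex neighborhood $U$ of $I$ such that*
$$
Z_n(a;x)\ne0\tag{4.1}
$$
*for all $n$, all $L$-regular $a$, and all $x\in U^n$.*

Thus, given $\theta,L,R$, there is $\varepsilon>0$ such that $P_\lambda(X_1,\dots,X_n;\theta)\neq0$ whenever $\lambda_i-\lambda_{i+1}\le L$, $1\le|X_j|\le R$ and $|\arg X_j|<\varepsilon$.

We shall compare $Z_n$ with $Y_n^\theta$. By Hurwitz's theorem we may assume that the $l_i$ are distinct. We also assume that $0$ is interior to $I$.

Call a domain *admissible* if it is bounded, convex, symmetric about $\mathbb R$, contains $0$, and has its closure in $\Omega\cap\{|\operatorname{Im}\varphi|<\pi\theta/4L\}$. By (1.4) and section 2, $\Lambda_n=\log Y_n$ is holomorphic on such a domain $U$. The Borel–Carathéodory inequality on a slightly larger domain gives
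$$
\|\Lambda_n\|_U\le Cn^2\qquad\text{if }|a_i|\le Cn.\tag{4.2}
$$
Define
$$
\mathcal K_n\psi(x)=e^{-\theta\Lambda_n(x)}\,\mathbb E\Big[e^{a_n(\varphi[x]-\varphi[x'])+\theta\Lambda_{n-1}(x')}\psi(x')\Big].
$$
This operator takes $Z_{n-1}e^{-\theta\Lambda_{n-1}}$ to $Z_ne^{-\theta\Lambda_n}$. By (1.3), neither it nor these functions change when a constant is added to $a$.

**Proposition.** *Let $U\supset I$ be admissible. There are an admissible domain $\mathcal D$ with $\mathcal D\cap\mathbb R=\operatorname{int}I$ and a compact set $K$ with $\mathcal D\subset K\subset U$ such that the following holds for large $n$.*

*(a) There is a holomorphic map $x\mapsto x^*$ from unordered $n$-tuples in $\mathcal D$ to unordered $(n-1)$-tuples in $\mathcal D$. It commutes with conjugation, and the maps for nested domains $\mathcal D$ agree.*

*(b) We have $c\le|\mathcal K_n1|\le C$ on $\mathcal D^n$.*

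*(c) Let $x\in\mathcal D^n$ have distinct coordinates. There are a random $x'\in\mathcal D^{n-1}$ and a complex random variable $G$ such that, for all symmetric holomorphic $\psi$ on $\mathcal D^{n-1}$,*
$$
\mathcal K_n\psi(x)=\mathcal K_n1(x)\;\mathsf E[G\psi(x')].
$$
*Moreover $\operatorname{dist}(x',x^*)\le C$ and $\mathsf E|G-1|^2+\mathsf E\operatorname{dist}(x',x^*)^2\le C/n$.*

The proposition is proved in sections 5 and 6.

*Proof of the theorem.* Start from an interval slightly longer than $I$. By *shrinking* we mean applying the proposition with the current domain as $U$ and a slightly shorter interval, still containing $I$ in its interior. We shrink finitely many times, discarding finitely many $n$ each time. By (b) and the Borel–Carathéodory inequality, we may assume that $\log\mathcal K_n1$ is bounded.

Let $A$ be symmetric, holomorphic and real at real points, with $\|A\|_U\le Cn$. By (3.2), the variable $\Delta=A(x')-A(x^*)$ is bounded and has $L^2$-norm $O(n^{-3/2}\|A\|_U)$. Hence $T_nA=\log\mathcal K_ne^A$ is defined on $\mathcal D^n$, and
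$$
\mathcal L_n\psi:=e^{-T_nA}\mathcal K_n(e^A\psi)=\mathsf E[G_A\psi(x')],\qquad G_A=Ge^\Delta/\mathsf E[Ge^\Delta].
$$
Here $\mathsf EG_A=1$ and $\mathsf E|G_A-1|^2\le C/n$. Using $|G_A|\le\operatorname{Re}G_A+\frac12|G_A-1|^2$ and (3.2), we get
$$
\|\mathcal L_n\psi\|_{\mathcal D}\le(1+C/n)\|\psi\|_{\mathcal D},\qquad
|\mathcal L_n\psi(x)-\psi(x^*)|\le Cn^{-3/2}\|\psi\|_U.\tag{4.3}
$$
Likewise, for a second function $A'$ of the same kind,
$$
T_n(A+A')=T_nA+A'(x^*)+O(n^{-3/2}\|A'\|_U).\tag{4.4}
$$
By continuity these estimates hold for all $x\in\mathcal D^n$.

Given functions $B_n=O(n)$, call $e_n=T_nB_{n-1}-B_n$ their defect. Starting from zero, define $B'_n(x)=B'_{n-1}(x^*)+e_n(x)$. By (4.4), after shrinking, the defect of $B_n+B_n'$ is $O\big(n^{-3/2}\sum_{m\le n}\|e_m\|\big)$. Begin with $B_n=0$ and make three such corrections. The defects are successively
$$
O(1),\quad O(n^{-1/2}),\quad O(n^{-1}),\quad O(n^{-4/3}).
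$$
All the functions constructed are real at real points.

With the final $B_n$, put $\psi_n=Z_ne^{-\theta\Lambda_n-B_n}$ and take $A=B_{n-1}$. Then $\psi_n=e^{e_n}\mathcal L_n\psi_{n-1}$. The first inequality in (4.3) gives $\|\psi_n\|_{\mathcal D}\le Cn^p$ for some $p$. After shrinking $\mathcal D$ to $\mathcal D'$, the second gives
$$
\|\psi_n\|_{\mathcal D'}\le\|\psi_{n-1}\|_{\mathcal D'}+Cn^{p-4/3}.
$$
This lowers $p$ by $1/3$ if $p>1/3$, and gives boundedness if $p<1/3$. We may choose $p$ not a multiple of $1/3$. So after finitely many steps $\psi_n$ is uniformly bounded on a neighborhood of $I$.

At real points $\mathcal L_n$ is a Markov operator, and $\sum\|e_n\|<\infty$. Hence $\psi_n\ge c$ on $I^n$. Apply the Schwarz lemma to $t\mapsto\psi_n(x+th)$, where $x\in I^n$ and $|h_j|\le1$. It gives (4.1) on a smaller neighborhood. The finitely many discarded $n$ are covered by positivity and compactness, after normalizing $a_n=0$. ∎

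**Remark.** Some hypothesis on the gaps is necessary. For $a=(n,0,\dots,0)$, Guionnet and Maïda [GM] found that the limit of $n^{-1}\log F(a,tx)$ can fail to be analytic in $t$. Zeros then approach the real axis.

Our hypothesis allows every Lipschitz profile of $a$ and every distribution of the $x_j$. It does not cover limiting densities of $l_i/n$ that vanish at an edge. For $\theta\ne1$ we also do not prove that $\varepsilon$ is independent of $R$.

Other complex versions of Rolle's theorem for exponential sums can be found in [W]. The identity (6.1) below is a loop equation, related to those of Gorin and Huang [GoH].

## 5. An invariant domain

In this section and the next, $a_n=0$ and $n$ is large. Let $K\subset U$ be a closed rectangle, symmetric about $\mathbb R$, that contains $I$ in its interior. Put $\Gamma=\partial K$ and $I'=K\cap\mathbb R$. Estimates on $\Gamma$ will also hold in a neighborhood of $\Gamma$. By $[\,\cdot\,]_+$ we denote the Cauchy projection onto functions holomorphic in $K$.

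Let $q(y)=q(y;x)$ be the average of $n^{-1}\partial_y\Lambda_{n-1}(y,\hat x)$ over all $\hat x$ obtained by deleting two entries of $x$. Put
$$
\zeta(y)=q(y)+\frac1n\sum_j\frac1{y-x_j},\qquad k_j=-n\frac{\partial q}{\partial x_j}.
$$
By (4.2) and (3.2), $q$ and $k_j$ are bounded. By (1.4),
$$
\partial_y\Lambda_{n-1}(y,\hat x)+\sum_j\frac1{y-\hat x_j}=\frac{z(\varphi(y))}{\sigma(y)},
$$
where $z$ is as in section 2, with $d=L/\theta$, $b_j=\varphi(\hat x_j)$ and $\alpha_0=a_{n-1}/\theta=O(1)$. So for $y,x_j\in I'$, formulas (2.1), (1.3) and (2.2) give
$$
1-k_j(y-x_j)^2\ge c,\qquad(\sigma q)'=\frac1n\sum\sigma(x_j)k_j,\tag{5.1}
$$
$$
\zeta(y)\ge c\ \text{ if }y>\max x_j,\qquad\zeta(y)\le-c\ \text{ if }y<\min x_j.\tag{5.2}
$$
For $x\in I^n$, (2.1) also gives $\operatorname{Im}(\sigma\zeta)\le-c\operatorname{Im}y$ on the upper half of $\Gamma$. Thus $|\zeta|\ge c$ on $\Gamma$, and $\zeta$ has winding number $-1$. This persists when all $x_j$ are close to $I$.

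Consequently $\zeta(y)\prod(y-x_j)$ has exactly $n-1$ zeros $x^*_k$ in $K$. The function $r=\exp(-[\log y\zeta]_+)$ has bounded logarithm on $K$, and
$$
r(y)\zeta(y)=\frac{\prod(y-x_k^*)}{\prod(y-x_j)}=g_{w^*}(y),\qquad w^*_j=\frac{r(x_j)}n.\tag{5.3}
$$
For real $x$ the function $r$ is positive on $I$, since it is real, does not vanish, and $\sum w_j^*=1$.

Write $I=[s_0-\ell,s_0+\ell]$. For a large $M$, and then a small $\eta$, put
$$
H(s)=\cosh M\ell-\cosh M(s-s_0),\qquad f=\sigma H,\qquad\mathcal D=\{s+i\eta v:\ s\in I,\ |v|<f(s)\}.
$$
Since $-f''(s)\ge cM^2\cosh M(s-s_0)$, this domain is convex.

Let $x_j=s_j+i\eta v_j\in\mathcal D$ and $u_j=(s_j,v_j)$. Take a point $y=s+i\eta f(s)$ on the upper boundary, with outer normal $\mathbf n=i-\eta f'(s)$. The lower boundary is treated by conjugation. Define
$$
\beta(s')=\int_0^1(\vartheta-1)f''(s+\vartheta(s'-s))\,d\vartheta,\qquad
\Theta(s',v)=\beta(s')+\frac{f(s')-v}{(s'-s)^2+\varepsilon_0},
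$$
where $\varepsilon_0>0$ is a small constant. Put $t_j=s_j-s$, $e_j=f(s_j)-v_j>0$, $\beta_j=\beta(s_j)$ and $\delta_j=\beta_jt_j^2+e_j$. Since $|y-x_j|^2\le t_j^2+C\eta^2\delta_j$, we have
$$
\operatorname{Re}\frac{\mathbf n}{y-x_j}=\frac{\eta\,\delta_j}{|y-x_j|^2}\ge(1-C\eta^2)\,\eta\,\Theta(u_j).\tag{5.4}
$$

**Lemma.** *For suitable $\varepsilon_0$ and $M$, and all small $\eta$,*
$$
\frac1n\sum_j\Theta(u_j)+\eta^{-1}\operatorname{Re}\big(\mathbf n\,q(y)\big)\ge c.\tag{5.5}
$$

*Proof.* Put $\gamma=-\sigma(s)H'(s)$. Then
$$
\beta_jt_j^2=\sigma(s_j)\big(H(s)-H(s_j)\big)-\gamma t_j.\tag{5.6}
$$
Expand the left side of (5.5) in $\eta$, using (5.6) and the identity in (5.1). Up to $O(\eta)$ it equals
$$
\frac1n\sum e_j\Big(\frac1{t_j^2+\varepsilon_0}-k_j\Big)+E,\qquad
E=\gamma q+\frac1n\sum\big((1-k_jt_j^2)\beta_j-\gamma k_jt_j\big),
$$
with $q$ and $k_j$ evaluated at the real points $s,s_j$. By (5.1) the first sum is nonnegative for small $\varepsilon_0$.

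It remains to bound $E$ from below. Assume $s\ge s_0$, so that $\gamma\ge0$. The other case is symmetric and uses the second half of (5.2). Take $\tau>0$ with $M\tau\ge1$. In the rest of the proof the constants do not depend on $M$ or $\tau$.

If $t_j\le-\tau$, use (5.6) and $H(s)-H(s_j)\ge-\sinh M(s-s_0)$. They show that the $j$-th summand of $E$ is at least $\gamma\big(|t_j|^{-1}-C/M\tau^2\big)$.

If $t_j>-\tau$, use $-f''(s')\ge cM\gamma e^{M(s'-s)}$. It gives $\beta_j\ge c\gamma/\tau$, so the summand is at least $\gamma(c/\tau-C)$.

Let $\omega$ be the proportion of indices of the second kind. Move these points to the left end of $I'$. This changes $q$ by $O(\omega)$, so (5.2) gives
$$
q+\frac1n\sum_{t_j\le-\tau}|t_j|^{-1}\ge c-C\omega.
$$
Therefore $E\ge\gamma\big(c+\omega(c/\tau-C)-C/M\tau^2\big)$. Choosing $\tau$ small and then $M$ large, we get $E\ge c\gamma$. We also have $E\ge cM^2-C\gamma$, because $\beta_j\ge cM^2$. The two inequalities together prove the lemma. ∎

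By (5.4) and (5.5), $\zeta$ has no zeros on $\partial\mathcal D$ for any $x\in\mathcal D^n$. Since $x^*=0$ when $x=0$, continuity gives $x^*\in\mathcal D^{n-1}$. This proves part (a) of the proposition.

## 6. Deformation of the Dirichlet integral

We now prove (b) and (c). By continuity we may assume that the $x_j$ are distinct.

The points $u_j$ lie in a fixed rectangle, which we embed in a torus. Identify $\xi\in\mathbb C^n$ with the measure $\sum\xi_j\delta_{u_j}$, and let $\|\xi\|$ be its norm in the Sobolev space $H^{-3}$. The dual space $H^3$ is an algebra embedded in $C^1$, and it has an orthonormal basis with $\sum\|h_m\|_\infty^2<\infty$. Put $\nu=(1/n,\dots,1/n)$ and $\mathcal V=\{\xi:\sum\xi_j=0\}$. A superscript $0$ means that $\eta$ is set to $0$ while the $u_j$ are kept.

*The saddle point.* Let $\tilde q$ be a primitive of $q$, and put
$$
\Phi(w)=\tilde q[x']-\tilde q[x]=\frac1{2\pi i}\oint_\Gamma\tilde q\,\frac{g_w'}{g_w}\,dy.
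$$
This function is homogeneous of degree $0$. We have $\partial\Phi/\partial w_j=1-\rho_w(x_j)$, where $\rho_w=1+[q/g_w]_+$. Moreover
$$
g_w\rho_w=\zeta+\sum_j\frac{X_j}{y-x_j},\qquad X_j=w_j\rho_w(x_j)-\frac1n.\tag{6.1}
$$
Indeed, the difference of the two sides is holomorphic inside and outside $\Gamma$ and vanishes at infinity. From (5.3) one finds $\rho_{w^*}=1/r$, so $X=0$ at $w^*$.

The Dirichlet measure is $\prod w_j^\theta$ times Lebesgue measure in the coordinates $\log w_j$ modulo constants. Substitute
$$
w=\frac{e^\chi\tilde w}{\langle e^\chi,\tilde w\rangle},\qquad\tilde w=\nu+\xi,\qquad\chi=\chi(\xi)\in H^3,
$$
with $\tilde w$ in the real simplex. Then $e^{\theta n\Phi(w)}\mathrm{Dir}(dw)$ becomes $Je^{\theta n\mathcal E(\xi,\chi)}\mathrm{Dir}(d\tilde w)$, where
$$
\mathcal E(\xi,\chi)=\Phi(e^\chi\tilde w)+\langle\chi,\nu\rangle-\log\langle e^\chi,\tilde w\rangle,\qquad
J=\det\nolimits_{\mathcal V}\big(1+N_\xi\,\chi'(\xi)\big),
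$$
and $N_\xi h=\tilde w\,(h-\langle h,\tilde w\rangle)$.

The function $\mathcal E$ is bounded and holomorphic when $\tilde w$ is near the simplex and $\chi$ is near $\log r^0$, with neighborhoods of fixed size. There $\mathcal E-\mathcal E^0=O(\eta)$. Since $X=0$ at $w^*$, the point $\xi=0$ is critical for $\mathcal E(\xi,\log r)$.

*The real measure.* Put $\Xi(\xi)=\mathcal E^0(\xi,\log r^0)-\mathcal E^0(0,\log r^0)=O(\|\xi\|^2)$. Let $\mathsf E$ be the expectation for the probability measure $\mathcal N^{-1}e^{\theta n\Xi}\mathrm{Dir}(d\tilde w)$. We claim that
$$
\mathsf E\,e^{cn\|\xi\|^2}\le C,\qquad c\le\mathcal N\le C.\tag{6.2}
$$
In proving this we take $\eta=0$.

Let $h$ be real with $|h|\le1$. Along the flow $w\mapsto e^{th}w$ the logarithm of the density has derivative $-\theta n\langle h,X\rangle$, and $\langle h,X\rangle$ has bounded derivative. Integration by parts gives
$$
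\big|\mathsf E\langle h,X\rangle e^{t\langle h,X\rangle}\big|\le\frac{C|t|}n\,\mathsf Ee^{t\langle h,X\rangle},
$$
so $\mathsf Ee^{t\langle h,X\rangle}\le e^{Ct^2/n}$. Using the basis $h_m$ and Jensen's inequality, we get $\mathsf Ee^{cn\|X\|^2}\le C$.

Next, (6.1) and (5.3) give $(g_w/g_{w^*})(\rho_wr)=1+O(\|X\|)$ on $\Gamma$. The first factor is holomorphic and nonzero outside $\Gamma$, and equals $1$ at infinity. The second is holomorphic inside. For small $\|X\|$, take logarithms and project to get $\rho_wr=1+O(\|X\|)$ on $K$. Since $w/r=(\nu+X)/(\rho_wr)$,
$$
\|\xi\|\le C\|X\|.\tag{6.3}
$$
If $\|X\|$ is not small, (6.3) is trivial because $\|\xi\|\le C$. This proves the first part of (6.2).

The mean of $\|\xi\|^2$ is $O(1/n)$ under the Dirichlet measure as well. So Jensen's inequality, applied to both measures, bounds $\mathcal N$ on both sides.

*The complex contour.* Let $\mathcal H,\mathcal H^0:\mathcal V\to\mathcal V^*$ be the Hessians at $0$ of $\mathcal E(\xi,\log r)$ and of $\Xi$. Then $\mathcal H-\mathcal H^0=O(\eta)$. Put $N=N_0$. For $\eta=0$ we have $X=(1-N\mathcal H^0)\xi+O(\|\xi\|^2)$. By (6.3), the operator $1-N\mathcal H^0$ and its transpose have uniformly bounded inverses. The contraction principle now gives $R:\mathcal V\to\mathcal V^*$, of norm $O(\eta)$, with
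$$
2(1-\mathcal H^0N)R=(\mathcal H-\mathcal H^0)(1+2NR)+R^t(N\mathcal HN-N)R.\tag{6.4}
$$
Lift $R$ to an operator into $H^3$ with the same norm. The quadratic part of $\mathcal E(\xi,\log r+R\xi)$ is
$$
\tfrac12\mathcal H(\xi+NR\xi,\xi+NR\xi)-\langle R\xi,\xi\rangle-\tfrac12\langle R\xi,NR\xi\rangle .
$$
By (6.4) it equals $\frac12\mathcal H^0(\xi,\xi)$.

Put $\chi_1(s,v)=\log\big(r(s+i\eta v)/r^0(s)\big)$, which is $O(\eta)$ in $H^3$. Let $\varsigma(\xi)\in[0,1]$ be a smooth function of $\|\xi\|^2$, equal to $1$ near $0$ and to $0$ for $\|\xi\|\ge\delta$. We take
$$
\chi(\xi)=\log r^0+\varsigma(\xi)(\chi_1+R\xi).\tag{6.5}
$$
The constant $\delta$ is chosen below, before $\eta$. Taylor's formula gives, on the whole simplex,
$$
\mathcal E(\xi,\chi(\xi))=\mathcal E(0,\log r)+\Xi(\xi)+O(\eta\|\xi\|^3).\tag{6.6}
$$

Multiplication by $\xi$, as a map $H^3\to H^{-3}$, has trace norm $O(\|\xi\|)$. To see this, split its Fourier matrix $(1+|m|)^{-3}\hat\xi(m-m')(1+|m'|)^{-3}$ into the parts $|m|\ge|m'|$ and $|m|<|m'|$. Then sum the norms of the columns of the first part and of the rows of the second. It follows that
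$$
J(\xi)=1+O(\eta),\qquad J(\xi)=J(0)+O(\|\xi\|).\tag{6.7}
$$

*The roots stay in $\mathcal D$.* Deform the real simplex to the contour (6.5) by multiplying $\varsigma$ by a factor that grows from $0$ to $1$. We must check that no $x'_k$ crosses $\partial\mathcal D$. Only $\|\xi\|\le\delta$ matters.

Take $y$ and $\mathbf n$ as in section 5. Put $u=(s,f(s))$, $\Delta_j=\chi_1(u_j)-\chi_1(u)$, and
$$
\Sigma=\sum_j\tilde w_j\operatorname{Re}\frac{\mathbf n}{y-x_j},\qquad
S(t)=\operatorname{Re}\sum_j\frac{\mathbf n\,\tilde w_j}{y-x_j}\,\frac{r^0(s_j)}{r^0(s)}\,e^{t\Delta_j}.
$$
Since $|y-x_j|^2\le|u-u_j|^2\le C\delta_j$, formula (5.4) gives
$$
\eta\sum_j\tilde w_j\frac{|h(u_j)-h(u)|}{|y-x_j|}\le C\|h\|_{H^3}\,\Sigma.\tag{6.8}
$$
Hence $S''=O(\eta\Sigma)$ on $[0,1]$. Clearly $S(0)\ge c\Sigma$.

The difference $S(1)-\Sigma$ is the integral against $\tilde w$ of the function
$$
\operatorname{Re}\Big(\mathbf n\,\frac{r(\cdot)/r(y)-1}{y-\cdot}\Big).
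$$
This function vanishes at $\eta=0$, so it is $O(\eta)$ in $H^3$. By (5.3), its integral against $\nu$ is $\operatorname{Re}(\mathbf nq(y))$. So (5.4) and (5.5) give $S(1)\ge c\eta$ for small $\delta$. Together with $S(1)\ge\Sigma-C\eta$, this yields $S(1)\ge c\Sigma$.

Therefore $S(t)\ge c\Sigma>0$ on $[0,1]$. By (6.8), replacing $\chi_1$ with $\chi_1+R\xi$ changes $S(t)$ by $O(\delta\Sigma)$. So for small $\delta$ we have $g_w(y)\ne0$ throughout the deformation.

In logarithmic coordinates the deformation is bounded, with bounded derivatives, and the integrand decays exponentially. By Stokes' theorem the deformation does not change the integral.

*End of the proof.* On the new contour $g_w-g_{w^*}=O(\|\xi\|)$ near $\Gamma$. Hence $\operatorname{dist}(x',x^*)\le C\|\xi\|$.

Apply (3.1) to $\Lambda_{n-1}$ at the point $x^*$, using (4.2). Every configuration $(y,\hat x)$ with $y\in K$ is at bounded distance from $x^*$. Averaging over $\hat x$, we see that $p-n\tilde q$ is within $O(1)$ of a constant on $K$. Applying (3.1) to $x'$ then gives
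$$
\Lambda_{n-1}(x')=\Lambda_{n-1}(x^*)+n\big(\Phi(w)-\Phi(w^*)\big)+O(\|\xi\|+1/n).
$$
Put $\mathcal S=\Lambda_{n-1}(x^*)+\sum\log r(x_j)$. With (6.6) and (6.7) we obtain
$$
\mathbb E\big[e^{\theta\Lambda_{n-1}(x')}\psi(x')\big]=J(0)\,\mathcal N\,e^{\theta\mathcal S}\,\mathsf E\big[e^W\psi(x')\big],\qquad
|W|\le C\big(\|\xi\|+n^{-1}+\eta n\|\xi\|^3\big).
$$
For small $\eta$, (6.2) gives $\mathsf E|e^W-1|^2\le C/n$. So (c) holds with $G=e^W/\mathsf Ee^W$.

Finally, repeat this section with $1$ in place of $\theta$ in the Dirichlet measure and in the exponent, keeping the same $\Lambda_{n-1}$. The quantity $\mathcal S$ is unchanged. For $\psi=1$ the left side is now $Y_n(x)$, by (1.2). Hence $\operatorname{Re}\Lambda_n=\operatorname{Re}\mathcal S+O(1)$, and (b) follows. ∎

## 7. Asymptotic expansion ([GGN, N, CD])

Fix $L\ge1$ and a compact interval $I\subset\Omega$ containing $0$. Let $\mathcal P_\varepsilon$ be the set of probability measures on $[-L,L]$ that give mass at least $|J|/2L$ to every interval $J$ of length at least $\varepsilon$ in the convex hull of their support. Put
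$$
\mu_a=\frac1n\sum\delta_{l_i/n},\qquad\nu_x=\frac1n\sum\delta_{x_j}.
$$
If $a$ is $L$-regular and $|l_i|\le Ln$, then $\mu_a\in\mathcal P_\varepsilon$ for large $n$.

**Theorem.** *There are $\varepsilon>0$, a compact complex neighborhood $V$ of $I$, and bounded weakly continuous functions $\mathcal F_k(\mu,\nu)$ of $\mu\in\mathcal P_\varepsilon$ and of a probability measure $\nu$ on $V$, such that for every $N$*
$$
\log Z_n(a;x)=\sum_{k=0}^{N-1}n^{2-k}\mathcal F_k(\mu_a,\nu_x)+O(n^{2-N}),\qquad n\to\infty.\tag{7.1}
$$
*The estimate is uniform over $x\in V^n$ and $L$-regular $a$ with $|l_i|\le Ln$.*

*If $\nu$ is supported on $I$ and is dilated by $t$, then $\mathcal F_k$ is holomorphic in $t$ near $[0,1]$. Its Taylor series at $t=0$ is obtained by expanding the logarithm of (1.1) formally in $1/n$.*

*Proof.* We use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [CGTH].

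Apply (4.1) with $8L$ in place of $L$. As in (4.2), $|\log Z_n|\le Cn^2$ on a convex neighborhood $U$ of $I$. Map $U$ conformally onto the unit disc, fixing $0$, and let $V=\{|z|\le\rho\}$ contain $I$ in its interior. Let $C_d$ be the component of degree $d$ of $n^{-2}\log Z_n$ in the coordinates $z_j$. On $V^n$ we have $|C_d|\le C\rho^d$.

Each shifted Jack polynomial is a polynomial in the sums $\sum_i\big((a_i-\theta i)^k-(-\theta i)^k\big)$, with coefficients independent of $n$. So by (1.1), for $n\ge d$,
$$
C_d=R_d(n;\mu_a,\nu_x).
$$
Here $R_d$ is a polynomial of weight at most $d$ in the moments of $\mu$, and of weight $d$ in the $z$-moments of $\nu$. It is rational in $n$. After multiplication by
$$
\Pi=\prod_{i,j\le d}\Big(1+\frac{j-1-\theta(i-1)}{n\theta}\Big)^d
$$
it becomes a Laurent polynomial in $1/n$ of degree $O(d^3)$.

We claim that for some $\varepsilon>0$ and $\rho_2<1$,
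$$
|R_d(m;\mu,\nu)|\le C\rho_2^d\qquad\text{for all }\mu\in\mathcal P_\varepsilon\text{ and all integers }m\ge M_d=Cd^6.\tag{7.2}
$$
Fix $\rho<\rho_1<1$. As in section 3, the first $d$ moments of $\nu$ are those of $m$ points in $|z|\le\rho_1$.

Suppose first that $\mu$ is supported on a subinterval of $[-L-1,L+1]$ of length at least $h$, and has density at least $1/4L$ there. Its $m$-quantiles $y_i$ have gaps at most $4L/m$. We seek a real polynomial $p$ of degree less than $d$ such that the points $y_i+p(y_i)$ have exactly the first $d$ moments of $\mu$.

Use the norm $\|p\|_2^2=m^{-1}\sum p(y_i)^2$. Markov's inequality gives $\|p\|_\infty\le Cd\|p\|_2$. Assign to $p$ the linear functional
$$
H'\longmapsto\frac1m\sum_i\big(H(y_i+p(y_i))-H(y_i)\big),\qquad\deg H\le d.
$$
The derivative of this map at $0$ is the identity, and its second derivative is $O(d^3)$ for $\|p\|_2\le d^{-3}$. The required value has norm $O(d/m)$. By the inverse function theorem there is a solution with $\|p\|_2=O(d/m)$, and then $|p|,|p'|\le1$.

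After multiplication by $m$, the new points are the $l_i$ of an $8L$-regular index. Hence $|R_d|\le C\rho_1^d$ for such $\mu$. Only the constant in $M_d$ depends on $h$.

Now let $\mu\in\mathcal P_\varepsilon$ with $\varepsilon=h^2$. Let $\mu_1$ be the average of the uniform distributions on the $h$-neighborhoods of the two endpoints of its support. Put
$$
\mu_{s,t}=(1-t)\,\mu*\mathrm{Unif}[-s,s]+t\mu_1 .
$$
For $s\in[h^2,h]$ and $t\in[h,\frac12]$ this measure is of the kind just treated. The value $R_d(m;\mu_{s,t},\nu)$ is a polynomial of degree at most $d$ in each of $s$ and $t$. By Chebyshev's extremal inequality, extrapolation to $s=t=0$ costs a factor $e^{Cd\sqrt h}$ with an absolute constant $C$. For small $h$ this proves (7.2).

For $|1/n|\le2/M_d$ we have $\frac12\le|\Pi|\le2$. By (7.2), $\Pi R_d$ is a polynomial in $1/n$, and it is $O(\rho_2^d)$ on an $M_d^{-2}$-dense subset of $[0,1/M_d]$. Markov's inequality extends this bound to the whole segment. It also bounds the $k$-th derivative by $C_kd^{C_k}\rho_2^d$.

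Let $R_{d,k}$ be the Taylor coefficients of $R_d$ in $1/n$. We conclude that
$$
|R_{d,k}|\le C_kd^{C_k}\rho_2^d,\qquad
\Big|C_d-\sum_{k<N}R_{d,k}\,n^{-k}\Big|\le C_Nd^{C_N}\rho_2^d\,n^{-N}
$$
for $n\ge M_d$. For $n<M_d$ the second inequality follows from the first and from $|C_d|\le C\rho^d$, since $(M_d/n)^N\ge1$.

Put $\mathcal F_k=\sum_dR_{d,k}$ and sum over $d$. This gives (7.1). The remaining assertions follow from the uniform convergence of the series. ∎

In particular, let $\kappa=0$, and let $a$ be as in the theorem. Suppose that the $x_j$ are real and bounded and that $\mu_a$ and $\nu_x$ converge. Then $\lim n^{-2}\log F(a,tx;\theta)$ is real analytic on the whole $t$-axis, so there is no phase transition at any real coupling.

**Remark.** The leading term of (7.1) was predicted by Matytsin [Ma] for the unitary integral, and obtained for $\theta=\frac12,1$ by Guionnet and Zeitouni [GZ]. Huang and McSwiggen [HM] treated Bessel functions, and Guionnet and Huang [GH] treated Jack polynomials. These works identify the limit through a variational problem and do not give lower order terms.

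For small coupling, the orthogonal and unitary limits were studied in [CGM]. In that regime the unitary integral was expanded to all orders by Guionnet and Novak [GN] and, for complex arguments, by Novak [N]. The case where all but finitely many $x_j$ vanish is the subject of [GP].

For $\kappa=0$ the formal coefficients are generating functions of monotone Hurwitz numbers [GGN] and of their deformation by Chapuy and Dołęga [CD]; see also [BCD]. In [CD] it is asked whether the $\beta$-deformed integrals have corresponding $1/n$-expansions. Formula (7.1) gives such expansions for every $\theta$ and every real coupling when one spectrum is $L$-regular.

## 8. Other applications

Let $\lambda$ have bounded gaps, and let the $X_j$ lie in a fixed segment of the positive axis.

Choose a monomial $X^m$ of $P_\lambda(X;\theta)$ with probability proportional to its contribution. For real $|h_j|\le1$ and $k\ge2$, the bound $|\log Z_n|\le Cn^2$ and Cauchy's estimate bound the $k$-th cumulant of $n^{-1}\sum h_jm_j$ by $C^kk!\,n^{2-k}$. So every limit law of these statistics, after centering, is Gaussian.

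The theorem of section 4 also makes Barvinok's interpolation method [B] applicable. The components $C_d$ with $d\le D=O(\log(n/\varepsilon))$ determine $P_\lambda(X)/P_\lambda(1,\dots,1)$ with relative error $\varepsilon$. By (1.1) they are found from the first $D$ power sums by linear algebra on partitions of size at most $D$. Once the power sums are known, this takes $e^{O(\sqrt D)}$ arithmetic operations.
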